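\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\title{Asymptotic self-similarity of large-data wave maps in energy-supercritical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behaviour of co-rotational wave maps from $(1+n)$-dimensional Minkowski spacetime into the $n$-sphere, $n\geq3$, for data of arbitrary size. Suppose that the data have a limit at null infinity and bounded scale-invariant derivatives. We prove that every weak solution obeying the energy inequality converges in the forward light cone to a single self-similar solution. Unless this limit is the singular equator map, the solution is smooth inside a later light cone, whatever singularities it has formed before. For $n\geq4$ the energy inequality is automatic, and the explicit self-similar solution whose local stability was recently proved by Bonk and Donninger is a global attractor. The main tool is an $\eps$-regularity theorem that requires no control beyond the energy near the centre.
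\end{abstract}

\maketitle

\section{Introduction}
A \emph{wave map} from Minkowski spacetime $\R^{1,n}$ into the sphere $\mathbb{S}^n\subset\R^{n+1}$ is a solution of
\[
\partial^\mu\partial_\mu U+(\partial^\mu U\cdot\partial_\mu U)U=0 .
\]
The dilation $U\mapsto U(\cdot/\lambda)$ multiplies the conserved energy by $\lambda^{n-2}$. For $n\geq3$ the energy therefore gives no control at small scales, and smooth solutions do break down. Most results on large solutions start from a special solution and show that its neighbours behave in the same way. Bonk and Donninger \cite{BD} did this for the future of an explicit self-similar solution, and sketched a conjectural picture in which further self-similar states take part in the dynamics. In this paper we classify the end states of co-rotational solutions with no smallness assumption.

\subsection{Symmetry reduction and self-similar solutions}
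Let $r=|x|$ and $m=\frac{n-1}{2}\geq1$. For a \emph{co-rotational} map $U=(\sin\psi(t,r)\frac xr,\cos\psi(t,r))$ the equation becomes
\begin{equation}\label{psi}
\psi_{tt}-\psi_{rr}-\frac{2m}{r}\psi_r+\frac{m\sin2\psi}{r^2}=0 .
\end{equation}
It is invariant under $\psi\mapsto-\psi$, under $\psi\mapsto\psi+\pi$, and under dilations. The function $u=\psi/r$, viewed as a radial function on $\R^{1,d}$ with $d=n+2$, solves
\begin{equation}\label{u}
\Box u:=(\partial_t^2-\Delta)u=F,\qquad F:=m\,\frac{2\psi-\sin2\psi}{r^3}.
\end{equation}
We call $\psi$ \emph{smooth} near a point of the axis $r=0$ if $(\psi-\ell\pi)/r$ is smooth on $\R^{1,d}$ near that point for some $\ell\in\Z$. Then $U$ is smooth as well.

A \emph{profile} is a function $g$ on $(0,1)$ such that $g(r/t)$ solves Eq.~\eqref{psi} for $0<r<t$ and has finite energy near the axis. By Lemma \ref{profiles}, every profile has a \emph{boundary value} $g(1)$. It is either \emph{regular}, meaning smooth on the axis, or it is an \emph{equator map} $g\equiv\frac\pi2+\ell\pi$. The basic regular example \cite{Sha,TS,BB} is
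\[
\psi^*(t,r)=g^*(r/t),\qquad g^*(y)=2\arctan\frac{y}{\sqrt{n-2}},\qquad u^*=\psi^*/r .
\]

\subsection{Solutions after blowup}
Large data can blow up, so a description of all futures has to allow weak solutions. Put $p=t-r$, $q=t+r$, $L=\partial_t+\partial_r=2\partial_q$ and $w=r^m\psi$. Then
\begin{equation}\label{w}
4w_{pq}=-r^{m-2}G(\psi),\qquad G(\psi):=m(m-1)\psi+m\sin2\psi .
\end{equation}
A \emph{path} is a polygonal curve $\Gamma$ in the half-plane $r\geq0$ along which $|dt|\leq dr$. Its energy is
\[
\E[\Gamma]=\int_\Gamma\big(\tfrac12w_t^2+\tfrac12w_r^2+P\big)\,dr+w_tw_r\,dt,\qquad
P:=\frac{m(m-1)}{2}\frac{w^2}{r^2}+m\,r^{2m-2}\sin^2\psi .
\]
The integrand is nonnegative along paths. It differs from the usual energy form of wave maps by the exact form $d(mw^2/2r)$.

\begin{definition}
We call $\psi$ a \emph{weak solution} in a region if $w$ is continuous, vanishes on the axis and solves Eq.~\eqref{w} in the sense of distributions for $r>0$, and if $\int(w_t^2+w_r^2)\,dr$ is bounded on the time slices of each bounded subregion. A weak solution is \emph{admissible} if all paths have finite energy and $\E[\Gamma_2]\leq\E[\Gamma_1]$ whenever $\Gamma_1,\Gamma_2$ run from the axis to a common point and $\Gamma_2$ starts no earlier than $\Gamma_1$.
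\end{definition}

Smooth solutions are admissible. For $n\geq4$ every weak solution is admissible (Proposition \ref{existence}).

\subsection{Main results}
We work in the forward cone $\mathcal C=\{t\geq r\}$ with data $\psi_\circ(r)=\psi(r,r)$ on its boundary. We assume
\begin{equation}\label{data}
\psi_\circ\in C^\infty([0,\infty)),\qquad \sup_r|(r\partial_r)^j\psi_\circ|<\infty\ \text{ for all }j\geq0,\qquad \lim_{r\to\infty}\psi_\circ(r)=\alpha\in\R .
\end{equation}

\begin{theorem}\label{main}
Let $n\geq3$ and let $\psi_\circ$ satisfy \eqref{data}. There is an admissible solution in $\mathcal C$ with these data. For every such solution $\psi$ the following holds.
\begin{enumerate}
\item There is a profile $g$ with $g(1)=\alpha$ such that $\psi(t,ty)\to g(y)$ as $t\to\infty$, locally uniformly for $y\in(0,1]$.
\item Suppose that $g$ is not an equator map, as is automatic for $\alpha\notin\frac\pi2+\pi\Z$. Then $\psi$ is smooth in $\{t-r>T\}$ for some $T$, and
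\[
\lim_{t\to\infty}\ \sup_{0<y\leq1}\frac{|\psi(t,ty)-g(y)|}{y}=0 .
\]
\item The limit $g$ depends only on $\alpha$ in each of these cases: $\alpha\in\pi\Z$; $n\geq4$ and $\operatorname{dist}(\alpha,\frac\pi2+\pi\Z)>\frac13$; $n\geq7$.
\end{enumerate}
\end{theorem}

The theorem also applies to the standard and the hyperboloidal Cauchy problem. Let $\Sigma$ be the slice $\{t=1\}$ or the hyperboloid $\Sigma_0=\{t^2-r^2=t,\ t\geq1\}$ of \cite{BD}, and let $D^+(\Sigma)$ be its future domain of dependence. We consider smooth co-rotational data $(\psi_0,\psi_1)=(\psi,\psi_t)|_\Sigma$, regarded as functions of $r$, with
\begin{equation}\label{symbol}
\sup_r\big(|(r\partial_r)^j\psi_0|+|(r\partial_r)^j(r\psi_1)|\big)<\infty\qquad\text{for all }j\geq0 .
\end{equation}
If $\psi_0$ and $r\psi_1$ have limits at infinity, then Theorem \ref{main} applies in the cone $\{t-r\geq1\}$, see Lemma \ref{reduction}. For the explicit solution this gives the following.

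\begin{theorem}\label{attractor}
Let $n\geq4$. Assume \eqref{symbol} and
\[
|\psi_0-\psi^*|+r|\psi_1-\partial_t\psi^*|\to0\qquad\text{along $\Sigma$ as }r\to\infty .
\]
Then there is a weak solution in $D^+(\Sigma)$ with these data. Every such solution is smooth in $\{t-r>T\}$ for some $T$, and $u=\psi/r$ satisfies
\[
\lim_{t\to\infty}\ t\sup_{r:\,(t,r)\in D^+(\Sigma)}|u(t,r)-u^*(t,r)|=0 .
\]
\end{theorem}

\subsection{Discussion}
\begin{remark}
The data in \cite{BD} are $(u^*+f_1,\partial_tu^*+f_2)$ on $\Sigma_0$, where $n$ is odd and $t^{m+1}f_i$ is a small function of $r/t$ that is smooth up to $r/t=1$. For $n\geq4$, Theorem \ref{attractor} covers all such data without the smallness, in even dimensions too. In particular, the slow decay $u(t,x)\simeq t^{-1}$ at fixed $x$ holds for all of them, including those that blow up on the way.
\end{remark}

\begin{remark}
The restriction $n\geq4$ in Theorem \ref{attractor} is necessary. For $n=3$ we have $g^*(1)=\frac\pi2$, and there are infinitely many smooth profiles with this boundary value \cite{Biz}. So other self-similar states do occur in the data class of \cite{BD} when $n=3$. By Theorem \ref{main}, the profiles with boundary value $\frac\pi2$ are then the only possible end states.
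\end{remark}

\begin{remark}
A regular profile satisfies $|g(0)-g(1)|<\pi$, and a smooth solution is constant along the axis. Hence, for $\alpha\notin\frac\pi2+\pi\Z$, a solution with $|\psi(0,0)-\alpha|\geq\pi$ cannot stay smooth: it has to shed its excess winding through singularities. For $n=3$ and $\alpha=0$ this behaviour was conjectured in \cite{BCT}.
\end{remark}

\begin{remark}
Unlike \cite{BD}, we obtain no rate of convergence. We do not claim that the continuation past a singularity is unique, and we do not decide whether solutions converging to an equator map are eventually smooth. The co-rotational symmetry is essential for our method.
\end{remark}

\subsection{Proof strategy}
In similarity variables, the flow in a forward cone is a damped wave equation on hyperbolic space. A renormalised energy is almost monotone, and this leads to convergence in the energy norm (Section \ref{sec:asymptotics}). Since that norm is supercritical, it does not exclude a small singular core that persists on the axis forever. Removing this core is the main task.
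\begin{itemize}
\item In Section \ref{sec:decay} we show that energy cannot be trapped near the axis. A trapped solution would produce a nontrivial time-invariant probability measure on finite-energy solutions. A Carleman estimate in the associated $L^2$ space shows that there is none.
\item In Section \ref{sec:regularity} we deduce $\eps$-regularity. Singularities of a radial solution leave the axis along outgoing rays, so derivatives in the direction $L$ stay under control. Together with the absence of trapping, this makes the scale-invariant energy decay at small scales, at any positive time after the data.
\item Section \ref{sec:proofs} combines the two parts.
\end{itemize}

\subsection{Related results}
Self-similar wave maps are harmonic maps on hyperbolic space \cite{Sha,CST}. They arise from homogeneous data \cite{Ger}, and large global solutions close to self-similar ones were built in \cite{CK}. The works closest to ours are \cite{BD} and \cite{SSW}. The latter proves, for $n=4$, forward stability of smooth self-similar solutions under perturbations that are small in the critical Sobolev space, up to finitely many unstable directions and under a non-resonance condition. The stability of the corresponding blowup is known even without symmetry \cite{DM}, and the evolution has been followed up to the future light cone of the singularity \cite{BDS,KK}. All of these results are perturbative. Dodson and Lawrie \cite{DL} treat large solutions for $n=3$, but assume a bound on the critical norm. This norm is infinite for $u^*$.

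We borrow several ideas. Eventual regularity of weak solutions goes back to Leray \cite{Ler}, and the proof of $\eps$-regularity by compactness and iteration follows a familiar scheme \cite{CKN,Lin}. The rigidity of non-radiating solutions is central to \cite{DKM,DL}. Our version rests instead on a Rellich-type argument in the style of Kato \cite{Kato} and on the Krylov--Bogolyubov construction of invariant measures. Monotone energies on hyperboloids appear in \cite{MZ,ST}, and a relative entropy for parabolic expanders in \cite{Der}. The use of a non-critical energy level in Proposition \ref{convergence} comes from the theory of chain recurrence \cite{Con}. The reduction of the profile equation to a damped pendulum is as in \cite{JK}.

\subsection{Notation}
We write $a\lesssim b$ for $a\leq Cb$. In Sections \ref{sec:decay} and \ref{sec:regularity} the constants depend only on $n$, unless stated otherwise. In the other sections they may depend on the solution. The energy of the path $\{t\}\times[0,R]$ is denoted by $E(t,R)$. Segments with constant $p$ are \emph{outgoing}, and segments with constant $q$ are \emph{incoming}.

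\section{Weak evolution}\label{sec:weak}
The right-hand side of Eq.~\eqref{w} is continuous for $r>0$. There, a weak solution is locally the sum of a $C^1$ function, an $H^1$ function of $p$ and an $H^1$ function of $q$. Hence energies of paths are well defined, the energy form is closed for $r>0$, and the usual multiplier identities hold for $r>0$.

Since $P\lesssim w^2/r^2$, Hardy's inequality gives $E(t,R)\simeq\int_0^R(w_t^2+w_r^2)\,dr$. Likewise, the energy of an outgoing segment from the axis is comparable to $\int(Lw)^2dr$. Along any path $\Gamma$, the function $w$ is $\frac12$-H\"older continuous with constant $\lesssim\E[\Gamma]^{1/2}$. In particular,
\begin{equation}\label{pointwise}
|w|\lesssim(r\,\E[\Gamma])^{1/2}\qquad\text{on every path $\Gamma$ that starts on the axis.}
\end{equation}

\begin{proposition}\label{existence}
For $n\geq4$, every weak solution in $\mathcal C$ is admissible. For $n\geq3$ and $\psi_\circ\in C^\infty([0,\infty))$, there is an admissible solution in $\mathcal C$ with data $\psi_\circ$.
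\end{proposition}

\begin{proof}
Let $n\geq4$ and view $\psi$ as a radial function on the subset $\{0\leq p\leq q\leq q_0\}$ of $\R^{1,n}$. The axis has zero capacity, so $\Box\psi=\Phi:=-mr^{-2}\sin2\psi$ holds across it. Extend $\Phi$ by zero. The forward solution of $\Box v=\Phi$ obeys the classical local energy estimate (see e.g.\ \cite{MT})
\[
\|\partial v\|_{L^\infty_tL^2_x}+\sup_{j\in\Z}2^{-j/2}\|\partial v\|_{L^2_{t,x}(r\simeq2^j)}\lesssim\sum_{j\in\Z}2^{j/2}\|\Phi\|_{L^2_{t,x}(r\simeq2^j)} .
\]
The right-hand side is finite because $\sum_{j\leq0}2^{j(n-3)/2}<\infty$. Moreover, $\psi-v$ is a free wave of finite energy. Approximate it by smooth free waves, and approximate $\Phi$ by test functions in the norm on the right. In the limit, the linear energy identity holds between any two paths from the axis to a common point. Its source term is the integrable function $\Phi\psi_t=-\partial_t(mr^{-2}\sin^2\psi)$. Thus energy is conserved.

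For existence, let $w_\circ=r^m\psi_\circ$. Solve Eq.~\eqref{w} in $\mathcal C\cap\{r\geq\eps\}$ with $w_\eps=0$ on $r=\eps$ and $w_\eps(r,r)=w_\circ(r-\eps)$. The nonlinearity is globally Lipschitz in $w$ there, so Picard iteration along characteristics gives a global solution, which conserves energy. Extend it by zero to $r<\eps$. The functions $w_\eps$ are locally uniformly $\frac12$-H\"older, and a subsequence converges to a weak solution.

It remains to check admissibility for $n=3$. Then $G$ is bounded, and Eq.~\eqref{w} gives $|\partial_qw_\eps|\lesssim1+|\log r|$ on bounded sets, as well as pointwise convergence of $\partial_qw_\eps$. So the energies of outgoing segments converge, while those of incoming segments can only drop in the limit. Also, $w_p$ equals an $L^2$ function of $p$ up to an error $O(1+|\log r|)$. Hence short paths near the axis carry little energy, and the energy of a path depends only on its endpoints. It therefore suffices to check admissibility when $\Gamma_1$ is outgoing and $\Gamma_2$ is incoming. That inequality is inherited from $w_\eps$.
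\end{proof}

Smoothness in the direction $L$ is transported inwards, whatever happens on the axis. Indeed,
\begin{equation}\label{transport}
\partial_p\partial_q^jw=-\tfrac14\partial_q^{j-1}\big(r^{m-2}G(\psi)\big),
\end{equation}
and the right-hand side contains only $L^i\psi$ with $i<j$. Since $G(0)=0$ and all derivatives of $G$ are bounded, induction on $j$ proves the following.

\begin{lemma}\label{crude}
Suppose that a weak solution is $C^j$ along an outgoing segment in $r>0$. Then $L^i\psi$, $i\leq j$, exist and are continuous on the incoming rays issuing from this segment, as long as $r>0$. Suppose that $\kappa\leq r\leq1$ and $|\psi|\leq M\leq M_0$ on a piece of such a ray, and that $|L^i\psi|\leq M$ for $i\leq j$ at its outer endpoint. Then $|L^i\psi|\leq C(n,j,\kappa,M_0)M$ on the whole piece.
\end{lemma}

\section{Local energy decay}\label{sec:decay}

\subsection{Rigidity of invariant measures}
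We start with two lemmas on ordinary differential equations.

\begin{lemma}\label{pendulum}
Let $\ddot g+\gamma(\xi)\dot g=m\sin2g$ on $(-\infty,\xi_0)$ with $\gamma\geq n-2$, and assume $\int_{-\infty}\dot g^2e^{(n-2)\xi}\,d\xi<\infty$. Then $H=\frac12\dot g^2-m\sin^2g$ satisfies $\dot H=-\gamma\dot g^2$ and $H\leq0$.
\end{lemma}

\begin{proof}
The identity is immediate. Since $\dot g^2\geq2H$, a positive value of $H$ would force $\dot g^2\gtrsim e^{-2(n-2)\xi}$ as $\xi\to-\infty$. This contradicts the assumption.
\end{proof}

\begin{lemma}\label{carleman}
Let $D$ be self-adjoint on a Hilbert space $\mathcal H$ and let $\nu>0$. Let $z:\R\to(\ker D)^\perp$ vanish near $-\infty$ and satisfy $z,z',e^\xi Dz\in L^2(\R;\mathcal H)$. Assume that
\[
z''+e^{2\xi}D^2z-\nu^2z=h
\]
holds after applying any spectral projection of $D$ onto a bounded set. If $0<\tau\neq\nu$ and $e^{\tau\xi}h\in L^2$, then
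\[
\|e^{\tau\xi}z\|_{L^2}\leq C_\tau\|e^{\tau\xi}h\|_{L^2},
\]
where $C_\tau$ depends only on $\tau$ and $\nu$, and $C_\tau\to0$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
Since $z\perp\ker D$, monotone convergence allows us to assume that $z$ and $h$ have spectrum in a compact subset of $\R\setminus\{0\}$. Put
\[
Q=\|z'\|^2+e^{2\xi}\|Dz\|^2-\nu^2\|z\|^2 .
\]
For large $\xi$ we have $Q\geq\|z'\|^2+\frac12e^{2\xi}\|Dz\|^2\geq\|z\|^2$, and
\[
Q'=2e^{2\xi}\|Dz\|^2+2\operatorname{Re}(h,z')\geq-2\|h\|Q^{1/2}.
\]
As $Q$ is integrable, it follows that $Q(\xi)^{1/2}\leq\int_\xi^\infty\|h\|$ for large $\xi$. By Young's inequality, $v=e^{\tau\xi}z$ satisfies $v,v',e^\xi Dv\in L^2$. It solves
\[
v''-2\tau v'+e^{2\xi}D^2v+(\tau^2-\nu^2)v=\tilde h:=e^{\tau\xi}h .
\]
Pairing with $v'$ and with $v$ and integrating over $\R$, we get, with all norms in $L^2(\R;\mathcal H)$,
\[
2\tau\|v'\|^2+\|e^\xi Dv\|^2\leq\|\tilde h\|\|v'\|,\qquad
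|\tau^2-\nu^2|\,\|v\|^2\leq\|v'\|^2+\|e^\xi Dv\|^2+\|\tilde h\|\|v\| .
\]
The first inequality gives $\|v'\|^2+\|e^\xi Dv\|^2\leq(\frac1{4\tau^2}+\frac1{2\tau})\|\tilde h\|^2$. The second then gives the claim.
\end{proof}

Let $\mathcal X$ be the set of $w\in C(\R\times[0,\infty))$ with $w(t,0)=0$ and $\|w_t\|_{L^\infty_tL^2_r},\|w_r\|_{L^\infty_tL^2_r}\leq2$. Under locally uniform convergence, $\mathcal X$ is a compact metrisable space on which time translations act continuously. For $w\in\mathcal X$ we have $|\psi|\leq2r^{1/2-m}$.

\begin{proposition}\label{rigidity}
Let $\mathbb P$ be a Borel probability measure on $\mathcal X$ that is invariant under time translations and carried by solutions of Eq.~\eqref{w} in $r>0$. Then $\mathbb P$ is the Dirac mass at $0$.
\end{proposition}

\begin{proof}
Time translations define a strongly continuous unitary group $e^{itD}$ on $\mathcal H=L^2(\mathcal X,\mathbb P)$. Let $\mathbf w(r)\in\mathcal H$ be the function $w\mapsto w(0,r)$. Then $e^{itD}\mathbf w(r)$ is the function $w\mapsto w(t,r)$. By Fubini's theorem and Hardy's inequality, $\mathbf w'$, $D\mathbf w$ and $\mathbf w/r$ belong to $L^2((0,\infty);\mathcal H)$.

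Fix $t$ and set $\mathbf v=(e^{itD}-1)\mathbf w$. Then $\mathbf v(r)\perp\ker D$. Test Eq.~\eqref{w} against products of functions of $t$ and of $r$, and use $G'(\psi)=m(m+1)+O(\min\{1,\psi^2\})$. After any bounded spectral projection, this gives
\[
\mathbf v''+D^2\mathbf v-\frac{m(m+1)}{r^2}\mathbf v=\mathbf h,\qquad\|\mathbf h(r)\|\lesssim r^{-2}\min\{1,r^{2-n}\}\|\mathbf v(r)\| .
\]
Write $\mathbf v=r^{1/2}z(\xi)$ with $\xi=\log r$. Then $z,z',e^\xi Dz\in L^2$, and $z$ solves the equation of Lemma \ref{carleman} with $\nu=n/2$ and $\|h\|\lesssim\min\{1,e^{-\xi}\}\|z\|$.

Let $\chi$ be a smooth cutoff that vanishes for $\xi\leq\xi_0-1$ and equals $1$ for $\xi\geq\xi_0$. The source for $\chi z$ is $\chi h+2\chi'z'+\chi''z$. By Lemma \ref{carleman}, $e^{\tau\xi}\chi z\in L^2$ implies $e^{(\tau+1/2)\xi}\chi z\in L^2$. Hence $e^{\tau\xi}\chi z\in L^2$ for all $\tau\geq0$. For large $\tau$ the term $\chi h$ can be absorbed, and so $\|e^{\tau\xi}\chi z\|_{L^2}=O(e^{\tau\xi_0})$ as $\tau\to\infty$. Thus $z=0$ for $\xi>\xi_0$. Since $\xi_0$ and $t$ were arbitrary, almost every $w$ is static.

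A static solution in $\mathcal X$ satisfies the hypotheses of Lemma \ref{pendulum} with $\gamma=n-2$. So $H$ is nonpositive and nonincreasing, while $H\geq-m\sin^2\psi\to0$ as $r\to\infty$. Hence $H\equiv0$, the function $\psi$ is constant, and therefore $\psi=0$.
\end{proof}

\subsection{Energy is not trapped at the centre}

\begin{proposition}\label{notrapping}
For every $\eta>0$ there are $R,\eps\in(0,\frac12]$ with the following property. If $\psi$ is a weak solution for $(t,r)\in[0,1]^2$ and $E(t,1)\leq\E\leq\eps$ for all $t$, then
\[
\int_0^1E(t,R)\,dt\leq\eta\,\E .
\]
\end{proposition}

\begin{proof}
We begin with a Morawetz estimate. Regard $P$ as a function of $(r,w)$, so that Eq.~\eqref{w} reads $w_{tt}-w_{rr}+P_w=0$. Let $a(r)=\min\{r,R\}\chi(r)$, where $\chi$ is a smooth cutoff with $\chi=1$ on $[0,\frac12]$ and $\chi(1)=0$. Multiply the equation by $aw_r$. Because $a(0)=0$, an auxiliary cutoff at the axis can be removed by dominated convergence. We obtain
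\[
\int_0^1\!\!\int_0^1\Big[\tfrac12a'(w_t^2+w_r^2)-a'P-aP_r\Big]dr\,dt=O(R\E).
\]
The region $r\geq\frac12$ contributes $O(R\E)$. For $r\leq\frac12$ we have $0\leq a'\leq a/r\leq1$, and hence $-a'P-aP_r\geq-\frac ar(P+rP_r)$. Furthermore,
\[
-(P+rP_r)=r^{n-3}\Big[\tfrac{m(m-1)}2\psi^2+m^2\psi\sin2\psi-m(2m-1)\sin^2\psi\Big].
\]
The bracket is $\frac{m(m+1)}2\psi^2+O(\psi^4)$ near $\psi=0$, and it is at least $-C|\psi|$ everywhere. It is thus at least $-C(|\psi|-c_0)_+$ for some $c_0>0$. Consequently,
\[
\int_0^1E(t,R)\,dt\lesssim R\E+\int_0^1\mathcal N(t)\,dt,\qquad\mathcal N(t):=\int_0^1(|\psi|-c_0)_+r^{n-3}\,dr .
\]

It remains to show that $\E^{-1}\int_0^1\mathcal N\,dt\to0$ along any sequence of solutions with $\E\to0$. Put $T=\E^{-1/(n-2)}$ and $\tilde\psi(t,r)=\psi(t/T,r/T)$. This is a solution on $[0,T]^2$ with energy at most $1$. Extend $\tilde w=r^m\tilde\psi$ evenly across $r=T$, by zero for $r\geq2T$, and constantly in $t$ outside $[0,T]$. Then $\tilde w\in\mathcal X$. Let $\mathbb P_T$ be the distribution of $\tilde w(t+\cdot,\cdot)$ for $t$ uniform in $[0,T]$. By scaling,
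\[
\E^{-1}\int_0^1\mathcal N\,dt\leq\int_{\mathcal X}N\,d\mathbb P_T,\qquad N(w):=\int_0^\infty(|\psi(0,r)|-c_0)_+r^{n-3}\,dr .
\]
The functional $N$ is continuous on $\mathcal X$, because its integrand vanishes for large $r$ and is at most $2r^{m-3/2}$. Any weak limit of $\mathbb P_T$ as $T\to\infty$ is translation invariant. It is also carried by solutions. Indeed, the weak form of Eq.~\eqref{w} against a fixed test function is a continuous functional on $\mathcal X$, and it vanishes outside a set of $\mathbb P_T$-measure $O(1/T)$. By Proposition \ref{rigidity}, $\int N\,d\mathbb P_T\to N(0)=0$.
\end{proof}

\section{Regularity near the axis}\label{sec:regularity}
Fix $k=n+3$ and $c=\frac1{100}$. We use the diamonds and the backward cone
\[
\D_\rho=\{-\rho\leq p\leq q\leq0\},\qquad\mathcal K=\{-\tfrac14\leq t\leq-r\}\subset\D_1 .
\]
In this section $\psi$ is an admissible solution in $\D_1$, and $w$ is smooth on the segment $\{p=-1,\ -\frac12\leq q\leq0\}$. Regarding $w$ as a function of $(p,q)$, define the scale-invariant quantities
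\[
A(\rho)^2=\rho^{2-n}\,\E[\D_\rho\cap\{p=-\rho\}],\qquad
X_j(\rho)=\rho^{j-m}\max_{-\rho/2\leq q\leq0}|\partial_q^jw(-\rho,q)|,\qquad
\delta(\rho)=A(\rho)+X_k(\rho).
\]
Thus $\delta(1)$ measures only the energy on the inner half of the initial cone. By admissibility, every path in $\D_\rho$ has energy at most $\rho^{n-2}A(\rho)^2$. By \eqref{pointwise}, $X_0\lesssim A$. By interpolation, $X_j\leq\eta X_k+C_\eta X_0$ for $j<k$ and $\eta>0$.

\subsection{Derivatives along outgoing rays}

\begin{lemma}\label{hierarchy}
If $X_0\leq1$ on $[\rho,1]$, then
\[
X_k(\rho)\leq\rho^2X_k(1)+C\int_\rho^1\Big(\frac\rho{\rho'}\Big)^2X_0(\rho')\,\frac{d\rho'}{\rho'} .
\]
\end{lemma}

\begin{proof}
On the segment that defines $X_j(\rho')$ we have $r\simeq\rho'$ and $|\psi|\lesssim1$. Moser's inequality and interpolation give
\[
\big|\partial_q^{k-1}(r^{m-2}G(\psi))\big|\lesssim\rho'^{\,m-1-k}(X_0+X_{k-1}),\qquad\text{hence}\qquad
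\big|\partial_q^{k-1}(r^{m-2}G(\psi))\big|\leq\rho'^{\,m-1-k}(X_k+CX_0).
\]
Integrating Eq.~\eqref{transport} in $p$, we find that $Z(\rho)=\rho^{m-k}X_k(\rho)$ satisfies
\[
Z(\rho)\leq Z(1)+\int_\rho^1\big(Z(\rho')+C\rho'^{\,m-k}X_0(\rho')\big)\frac{d\rho'}{\rho'} .
\]
Gr\"onwall's inequality gives the claim with the exponent $k-m-1\geq2$ in place of $2$.
\end{proof}

For the linear equation, such derivatives are enough to control the solution on the axis.

\begin{lemma}\label{linear}
Let $u,F$ be radial functions on $\mathcal K\subset\R^{1,d}$ with $\Box u=F$ for $r>0$. Assume that $L^ju$ and $L^jF$ are continuous for $r>0$ and $j<k$, and that
\[
|u|\leq r^{-n/2},\qquad|(rL)^jF|\leq r^{-3/2},\qquad|L^ju|\leq1\ \text{ where }r\geq c .
\]
Then $|u|\lesssim1$ in $\D_c$. If $F=0$, then also $|\partial u|\lesssim1$ in $\D_c$.
\end{lemma}

\begin{proof}
The equation holds across the axis, since a cutoff at $r\simeq\eps$ produces an error $O(\eps^{d-2-n/2})$. For $t>0$ the forward fundamental solution $K$ is a multiple of $\chi_+^{-m-1}(t^2-|x|^2)$. Here $(\chi_+^{a})'=\chi_+^{a-1}$, and $\chi_+^a$ is locally bounded for $a\geq0$ \cite[Sections 3.2 and 6.2]{Hor}. The distribution $K$ is homogeneous of degree $1-d$ and smooth inside the cone.

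Fix an interior point $z_0=(t_0,x_0)$ of $\D_c$ with $r_0=|x_0|>0$. Only values in the backward cone of $z_0$ enter below. Let $h$ be supported where $r\simeq\rho$, $r\geq2r_0$ and $|t-t_0|\lesssim\rho$. On the part of this set with $t\leq t_0$, the function $Q=(t_0-t)^2-|x_0-x|^2$ satisfies
\[
LQ=-2(t_0-t)-2\big(r-x_0\cdot\tfrac xr\big)\leq-r .
\]
We can therefore write $\chi_+^{a}(Q)=(LQ)^{-1}L\chi_+^{a+1}(Q)$ and integrate by parts until the kernel is bounded. This gives
\begin{equation}\label{kernel}
|\partial^\beta K*h\,(z_0)|\lesssim_\beta\rho^{2-|\beta|}\max_{j\leq\lceil m\rceil+1+|\beta|}\|(\rho L)^jh\|_\infty .
\end{equation}
For $|\beta|\leq2$ only orders $j<k$ occur.

Choose $\chi(t)$ with $\chi=0$ for $t\leq-\frac15$ and $\chi=1$ for $t\geq-\frac18$. Near $z_0$,
\begin{equation}\label{representation}
u=K*(\chi F)+2\,\partial_tK*(\chi'u)-K*(\chi''u).
\end{equation}
In the last two terms, split $u$ smoothly into parts supported in $r\leq\frac1{20}$ and in $r\geq\frac1{40}$. The first part is integrable and lies well inside the backward cone of $z_0$, where the kernel is smooth. The second part is handled by \eqref{kernel}. So these two terms and their first derivatives are bounded.

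Next decompose $\chi F$ smoothly into a piece supported in $r\leq4r_0$, for which we set $\rho=r_0$, and pieces supported in $\rho/2\leq r\leq2\rho$ with $\rho=2^ir_0\lesssim1$, $i\geq2$. Split each piece into an early part with $t_0-t\geq10\rho$ and a late part with $t_0-t\leq20\rho$.

On the early parts the kernel is $O((t_0-t)^{1-d})$, so they contribute $O(\rho^{2-d}\rho^{d-3/2})=O(\rho^{1/2})$. The late parts of the dyadic pieces contribute $O(\rho^{1/2})$ by \eqref{kernel}. The late part of the innermost piece has $L^1_tL^2_x$ norm $O(r_0^{(d-1)/2})$. It generates a radial wave $v$ with
\[
|v(z_0)|\lesssim r_0^{1-d/2}\|\nabla v(t_0)\|_{L^2}\lesssim r_0^{1/2}.
\]
Summing over $\rho$ finishes the proof.
\end{proof}

\subsection{Small energy implies regularity}

\begin{lemma}\label{iteration}
There are $\theta\in(0,c/3)$ and $\eps_1>0$ such that $\delta(1)\leq\eps_1$ implies $\delta(\theta)\leq\theta^{2/3}\delta(1)$.
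\end{lemma}

\begin{proof}
We fix $\theta$ at the end, and no implicit constant depends on it. Consider solutions $\psi_i$ with $0<\delta_i:=\delta_i(1)\to0$. It suffices to show that, along a subsequence,
\begin{equation}\label{goal}
\limsup_i\,\delta_i(\theta)/\delta_i\lesssim\theta .
\end{equation}
The functions $w_i/\delta_i$ are uniformly $\frac12$-H\"older on $\D_1$. So a subsequence converges uniformly to some $\bar w$ with $|\bar w|\lesssim r^{1/2}$. By Lemma \ref{crude} and interpolation, the $q$-derivatives of order less than $k$ converge uniformly on $\{q\geq-\frac12,\ r\geq\kappa\}$ for each $\kappa>0$, with bounds that depend only on $n$ and $\kappa$. The function $\bar u=r^{-m-1}\bar w$ solves $\Box\bar u=0$ for $r>0$. By Lemma \ref{linear},
\begin{equation}\label{limit}
|\bar w|+r|L\bar w|\lesssim r^{m+1}\qquad\text{in }\D_c .
\end{equation}
Hence $X_{0,i}(\rho)\lesssim(\rho+o(1))\delta_i$ uniformly for $\rho\in[\theta,1]$. Lemma \ref{hierarchy} now gives $\limsup_iX_{k,i}(\theta)/\delta_i\lesssim\theta$.

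To estimate $A_i(\theta)$, apply Proposition \ref{notrapping} with $\eta=\theta^n$, after rescaling, on the square $-2\theta\leq t\leq-\theta$, $0\leq r\leq\theta$. This gives $R\in(0,\theta)$ independent of $i$, and for large $i$ a time $t_i\in[-2\theta,-\theta]$ with $E_i(t_i,R)\leq\theta^n\delta_i^2$. Let $\Gamma_i$ be the outgoing segment from $(t_i,R)$ to the ray $q=0$. It lies in $\D_{3\theta}\cap\{r\geq R\}$. By admissibility, the uniform convergence of $w_i/\delta_i$ and $Lw_i/\delta_i$ on this set, and \eqref{limit},
\[
\theta^{n-2}A_i(\theta)^2\leq E_i(t_i,R)+\int_{\Gamma_i}\big(\tfrac12(Lw_i)^2+P\big)\,dr\lesssim\Big(\theta^n+\int_0^{2\theta}r^{2m}\,dr+o(1)\Big)\delta_i^2 .
\]
This proves \eqref{goal}. Finally choose $\theta$ so small that the bound in \eqref{goal} is less than $\theta^{2/3}$.
\end{proof}

\begin{theorem}\label{epsreg}
There is $\eps_0=\eps_0(n)>0$ such that $\delta(1)\leq\eps_0$ implies
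\begin{equation}\label{holder}
|(rL)^j\psi|\lesssim\delta(1)\,r^{2/3}\qquad\text{in $\mathcal K$ for }j\leq k .
\end{equation}
Moreover, $u=\psi/r$ satisfies $|u|\lesssim\delta(1)$ in $\D_c$, and $u$ is smooth in the interior of $\D_c\subset\R^{1,d}$.
\end{theorem}

\begin{proof}
For $q_0\in[-\frac14,0]$ consider the diamond whose vertices on the axis are $q_0-\frac12$ and $q_0$. By Lemma \ref{crude}, its quantity $\delta$ is $\lesssim\delta(1)$. Iterate Lemma \ref{iteration} in this diamond, and use the monotonicity of $\rho^{n-2}A(\rho)^2$ at the intermediate scales. This gives $X_0(\rho)\lesssim A(\rho)\lesssim\delta(1)\rho^{2/3}$ for $\rho\leq\frac12$. Lemma \ref{hierarchy} and interpolation give the same bound for all $X_j$ with $j\leq k$. Evaluating at $q=q_0$ yields \eqref{holder}.

The nonlinearity in Eq.~\eqref{u} is cubic in $\psi$, so $|(rL)^jF|\lesssim\delta(1)^3r^{-1}$. Lemma \ref{linear} gives $|u|\lesssim\delta(1)$ in $\D_c$.

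Let $z_0$ be an interior point of $\D_c$ on the axis, and suppose that $u\in H^N$ near $z_0$. This is true for $N=0$. Since $u$ is bounded and $F$ is a smooth function of $(x,u)$, also $F\in H^N$ near $z_0$. Use Eq.~\eqref{representation} with a cutoff $\chi$ that is switched on just before $z_0$. The first term is in $H^{N+1}$ near $z_0$ by the energy estimate. The other two are smooth near $z_0$ by \eqref{kernel}, because all $L$-derivatives of $u$ are continuous for $r>0$. So, for every $N$, we have $u\in C^N$ in some neighbourhood of $z_0$. Finally, the analogue of Eq.~\eqref{transport} with $p$ and $q$ interchanged carries the $p$-derivatives away from the axis along outgoing rays. Mixed derivatives are given by Eq.~\eqref{w}.
\end{proof}

\section{Self-similar asymptotics}\label{sec:asymptotics}
Inside $\mathcal C$ we use the coordinates
\[
s=\log p,\qquad\sigma=\tfrac12\log(q/p)=\operatorname{artanh}(r/t),
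\]
and the weight $\mu=\sinh^{2m}\sigma$. Then $\partial_s=t\partial_t+r\partial_r$ and $\partial_\sigma=qL$, and Eq.~\eqref{psi} becomes
\begin{equation}\label{similarity}
(\mu\psi_\sigma)_\sigma-\frac{m\mu\sin2\psi}{\sinh^2\sigma}=2(\mu\psi_s)_\sigma+(2m\mu-\mu')\psi_s .
\end{equation}

\subsection{Profiles}
Profiles are the $s$-independent solutions. In the variable $\xi=\log\tanh\frac\sigma2\in(-\infty,0)$ they solve
\begin{equation}\label{ode}
\ddot g+\gamma\dot g=m\sin2g,\qquad\gamma=(n-2)\cosh\sigma .
\end{equation}
Lemma \ref{pendulum} applies. So $|\dot g|\leq\sqrt{2m}\,|\sin g|$, and the boundary value at $\xi=0$ exists.

The point $y=r/t=0$ is a regular singular point with exponents $1$ and $1-n$. By the standard theory, the solutions that tend to $0$ there form a family $g_a=ay+O(y^3)$, $a\in\R$. They are odd and analytic in $y$ near $0$, and analytic in $a$. Let $b(a)$ be the boundary value of $g_a$.

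\begin{lemma}\label{profiles}
Every profile is an equator map or has the form $\ell\pi+g_a$. For $a>0$ we have $0<g_a<\pi$ and $0<b(a)<\pi$. For each $\alpha$, the set of profiles with boundary value $\alpha$ is countable.
\end{lemma}

\begin{proof}
Since $-m\leq H\leq0$, we have $\int_{-\infty}\dot g^2<\infty$. As $\ddot g$ is bounded near $-\infty$, it follows that $\dot g\to0$ there. Since $H$ converges, so does $g$, and its limit is a zero of $\sin2g$. If the limit is in $\frac\pi2+\pi\Z$, then $H\equiv-m$ and $g$ is constant. Otherwise $g=\ell\pi+g_a$.

For $a>0$ the function $H$ is negative and decreasing, and $m\sin^2g_a\geq-H$. This gives the bounds on $g_a$ and $b(a)$.

For $\sigma\geq1$, integrating Eq.~\eqref{similarity} twice gives a Volterra equation for $g_a$ whose kernel at $\sigma'$ is $O(e^{-2\sigma'})$. Hence $b$ is real analytic. It is not constant, as $b(0)=0$. So its level sets are discrete.
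\end{proof}

\begin{lemma}\label{unique}
In each case of Theorem \ref{main}(3), there is at most one profile with boundary value $\alpha$.
\end{lemma}

\begin{proof}
The case $\alpha\in\pi\Z$ follows from Lemma \ref{profiles}. Let $g=g_a$ with $a>0$. By Eq.~\eqref{ode}, $\dot g>0$ until $g$ first exceeds $\frac\pi2$. Suppose that $h\geq0$ is a smooth function on $[0,\frac\pi2]$ with
\[
h(0)=0,\qquad n-2+h'>0,\qquad(n-2+h'(g))h(g)\geq m\sin2g .
\]
Then $Y=\dot g-h(g)$ satisfies $\dot Y\leq-(\gamma+h')Y$ and tends to $0$ at $-\infty$. Hence $\dot g\leq h(g)$ up to the first time $g$ reaches $\frac\pi2$.

For $n\geq7$ we can take $h=\sin2g$, which gives $b(a)<\frac\pi2$. For $n\geq4$ we can take $h=\frac13\sin g\,(2+\cos g)$, because
\[
(n-2+h')h-m\sin2g=\tfrac29\sin g\,(1-\cos g)\big[(1-\cos g)(5+\cos g)+3(n-4)\big]\geq0 .
\]
So if $g$ reaches $\frac\pi2$, it does so with $\dot g\leq\frac23$. While it keeps rising we have $\ddot g\leq-2\dot g$, and hence $g\leq\frac\pi2+\frac13$. If it turns, then $H\leq-m\cos^2\frac13$ from that time on. In either case $|b(a)-\frac\pi2|\leq\frac13$.

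By symmetry, it remains to show that $b(a)\neq b(a')$ if $0<a<a'$ and both profiles stay below $\frac\pi2$. Use the value $\vartheta$ of the profile as the independent variable. Let $\xi_a(\vartheta)$ be the inverse function of $g_a$ and put $v_a=\dot g_a(\xi_a)$. Then
\[
\frac{d}{d\vartheta}(v_{a'}-v_a)=\gamma(\xi_a)-\gamma(\xi_{a'})-\frac{m\sin2\vartheta}{v_av_{a'}}(v_{a'}-v_a),\qquad
\frac{d}{d\vartheta}(\xi_a-\xi_{a'})=\frac1{v_a}-\frac1{v_{a'}} .
\]
As $\vartheta\to0$, we have $v_{a'}-v_a\to0$ and $\xi_a-\xi_{a'}\to\log(a'/a)>0$. Since $\gamma$ is increasing, the first equation gives $v_{a'}\geq v_a$ as long as $\xi_a>\xi_{a'}$. The second then gives $\xi_a-\xi_{a'}\geq\log(a'/a)$ throughout. If $b(a)=b(a')$, both $\xi_a$ and $\xi_{a'}$ would tend to $0$, a contradiction.
\end{proof}

\subsection{Behaviour near null infinity}
From now on $\psi$ is as in Theorem \ref{main}. By \eqref{data} and admissibility, every path in $\{q\leq\lambda\}$ has energy $\lesssim\lambda^{n-2}$ for $\lambda\geq1$. By \eqref{pointwise} and Lemma \ref{crude}, for $q\geq1$ and $s\geq0$ respectively,
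\begin{equation}\label{apriori}
|\psi|\lesssim(q/r)^{m-1/2},\qquad|(qL)^j\psi|\leq C_{j,\kappa}\ \text{ if }r\geq\kappa q,\qquad
\int_0^R\Big(\psi_\sigma^2+\frac{\psi^2}{\sigma^2}\Big)\mu\,d\sigma\leq C_R .
\end{equation}
Together with the H\"older bounds, this shows that the dilations $\psi(\lambda\,\cdot)$ are precompact as $\lambda\to\infty$, locally uniformly on $\{0<r\leq t\}$ and together with all $q$-derivatives. Every limit solves Eq.~\eqref{psi} and equals $\alpha$ on $p=0$.

We need a reference solution near null infinity. Solve Eq.~\eqref{ode} for $\sigma\geq1$ with initial value $a$ and zero initial slope. Then $H\leq0$ and $|\dot g|\leq\sqrt{2m}$. So the boundary value is continuous in $a$ and differs from $a$ by a bounded amount. Hence there is a solution $f(\sigma)$ on $[1,\infty)$ with boundary value $\alpha$. Put $\phi=\psi-f$.

\begin{lemma}\label{scri}
There are $\sigma_0\geq1$ and $C_0$ such that, for every $R>\sigma_0$,
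\[
\limsup_{s\to\infty}\ \max_{\sigma_0\leq\sigma\leq R}e^{2m\sigma}\big(|\phi|+|\phi_\sigma|\big)\leq C_0 .
\]
\end{lemma}

\begin{proof}
It suffices to prove such a bound uniformly for all limits $\psi_\infty$ of dilations. Let $\zeta=r^m(\psi_\infty-f)$ on $\{q\geq\kappa p\}$, where $\kappa=e^{2\sigma_0}$. Then $\zeta=0$ on $p=0$, and $|\zeta|\lesssim(\kappa p)^m$ on $q=\kappa p$. Also $|\zeta_{pq}|\leq C_1q^{-2}|\zeta|$ with $C_1=C_1(n)$. For fixed $q_1$ set
\[
Z(p)=\sup\{|\zeta(p',q)|:p'\leq p,\ \kappa p'\leq q\leq q_1\}.
\]
Integrating first in $p$ and then in $q$ gives
\[
|\zeta_q|\leq C_1p\,q^{-2}Z(p),\qquad Z(p)\leq C(\kappa p)^m+C_1\kappa^{-1}Z(p).
\]
Choose $\kappa\geq2C_1$. Then $Z(p)\lesssim p^m$ uniformly in $q_1$. Therefore $|\psi_\infty-f|+q|\partial_q(\psi_\infty-f)|\lesssim(p/q)^m=e^{-2m\sigma}$.
\end{proof}

\subsection{The evolution converges to a single profile}
Admissibility and the closedness of the energy form give
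\[
E(t_2,R)-E(t_1,R)\leq\int_{t_1}^{t_2}w_tw_r(t,R)\,dt\qquad\text{for }t_1<t_2 .
\]
So the energy law holds as an inequality against nonnegative test functions, including those that do not vanish on the axis. The momentum law holds exactly against test functions that do vanish there. Combining the two with the weights $t(pq)^{-m}$ and $r(pq)^{-m}$ amounts to multiplying Eq.~\eqref{similarity} by $\psi_s$. It gives, up to the axis,
\begin{equation}\label{monotone}
\partial_s(\mu\,e[\psi])+\partial_\sigma\big(\mu\psi_s(\psi_s-\psi_\sigma)\big)+2m\mu\psi_s^2\leq0,\qquad
e[\psi]:=\tfrac12\psi_\sigma^2+\frac{m\sin^2\psi}{\sinh^2\sigma} .
\end{equation}
The integral of $\mu\,e[\psi]$ over $(0,\infty)$ diverges in general, so we renormalise. For $R\geq1$ let
\[
V_R(s)=\int_0^Re[\psi]\,\mu\,d\sigma-\int_1^Re[f]\,\mu\,d\sigma-\mu(R)f'(R)\phi(s,R).
\]
The equation for $f$ gives
\begin{equation}\label{tail}
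\partial_RV_R=\mu\Big[\tfrac12\phi_\sigma^2+\frac{m(\sin^2\psi-\sin^2f-\phi\sin2f)}{\sinh^2R}\Big]=O\big(\mu(\phi_\sigma^2+\phi^2)\big).
\end{equation}
In the integrated form of \eqref{monotone}, the boundary term for $V_R$ at $\sigma=R$ is $\mu\psi_s(\phi_\sigma-\psi_s)\leq\frac14\mu\phi_\sigma^2$. Hence, for $s_1<s_2$ outside a null set,
\begin{equation}\label{almost}
V_R(s_2)+2m\int_{s_1}^{s_2}\!\!\int_0^R\psi_s^2\mu\,d\sigma\,ds\leq V_R(s_1)+\frac14\int_{s_1}^{s_2}\mu(R)\phi_\sigma(s,R)^2\,ds .
\end{equation}
By Lemma \ref{scri} we can choose a nondecreasing integer-valued function $R(s)\to\infty$ such that, for large $s$,
\begin{equation}\label{slow}
|\phi|+|\phi_\sigma|\leq(C_0+1)e^{-2m\sigma}\qquad\text{for }\sigma_0\leq\sigma\leq R(s).
\end{equation}
Put $V(s)=V_{R(s)}(s)$. By \eqref{apriori}, \eqref{tail} and \eqref{slow}, $V$ is bounded for large $s$. Together with \eqref{almost}, they give
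\begin{equation}\label{lyapunov}
V(s_2)+2m\int_{s_1}^{s_2}\!\!\int_0^{R(s_1)}\psi_s^2\mu\,d\sigma\,ds\leq V(s_1)+o(1)\qquad\text{for }s_1<s_2\leq s_1+1,\quad s_1\to\infty .
\end{equation}
We discard a null set of times so that \eqref{almost} holds for integer $R$, and Eq.~\eqref{similarity} holds at each fixed $s$. After a dilation we may assume that no integer time is discarded. For a profile $g$ with boundary value $\alpha$, let $V[g]$ be the limit of the corresponding $V_R$ as $R\to\infty$, whenever it exists.

\begin{lemma}\label{PS}
Suppose that $s_i\to\infty$ and $\int_0^R\psi_s(s_i,\sigma)^2\mu\,d\sigma\to0$ for every $R$. Along a subsequence, $\psi(s_i,\cdot)$ converges in $C^\infty_{\mathrm{loc}}(0,\infty)$ to a profile $g$ with boundary value $\alpha$. Moreover $V(s_i)\to V[g]$, and $\eta_i=\psi(s_i,\cdot)-g$ satisfies
\begin{equation}\label{strong}
\int_0^1\big(\eta_i'^2+\sigma^{-2}\eta_i^2\big)\mu\,d\sigma\to0 .
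\end{equation}
\end{lemma}

\begin{proof}
By \eqref{apriori} a subsequence converges, and the limit $g$ has finite energy near $0$. The right-hand side of Eq.~\eqref{similarity} tends to zero in distributions, so $g$ is a profile. By \eqref{slow} its boundary value is $\alpha$.

Subtract the equations for $\psi$ and $g$ and test with $\chi\eta_i$, where $\chi$ is a cutoff that equals $1$ on $[0,1]$ and is supported in $[0,2]$. With \eqref{apriori} we get
\[
\int_0^1\eta_i'^2\mu\,d\sigma\lesssim\Big(\int_0^2\psi_s^2\mu\,d\sigma\Big)^{1/2}+\int_0^2|\eta_i|\,\sigma^{2m-2}\,d\sigma .
\]
The last integrand is $\lesssim\sigma^{m-3/2}$ and tends to zero pointwise, so the right-hand side tends to zero. Hardy's inequality gives \eqref{strong}. Hence $V_R(s_i)$ converges for each $R$, and the tails are uniformly small by \eqref{tail} and \eqref{slow}.
\end{proof}

\begin{proposition}\label{convergence}
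For every $R$ we have
\begin{equation}\label{dissipation}
\lim_{s\to\infty}\int_s^{s+1}\!\!\int_0^R\psi_s^2\mu\,d\sigma\,ds'=0 .
\end{equation}
Moreover, $\psi(s,\cdot)$ converges in $C^\infty_{\mathrm{loc}}(0,\infty)$ to a profile with boundary value $\alpha$.
\end{proposition}

\begin{proof}
We first show that $V(i)$ converges along the integers. Otherwise, by Lemma \ref{profiles}, there is a number $v$ with $\liminf V(i)<v<\limsup V(i)$ that is not of the form $V[g]$. For infinitely many $i$ we have $V(i)\leq v<V(i+1)$. Along these $i$, \eqref{lyapunov} shows that $V\to v$ uniformly on $[i,i+1]$ and that the dissipation over $[i,i+1]$ tends to zero. So there are times $s_i\in[i,i+1]$ to which Lemma \ref{PS} applies. It gives $v=V[g]$ for some $g$, a contradiction.

Now \eqref{lyapunov} implies \eqref{dissipation}. By Lemma \ref{PS}, every limit point of $\psi(s,\cdot)$ is then a profile with boundary value $\alpha$. The orbit is continuous and precompact in $C^\infty_{\mathrm{loc}}(0,\infty)$, so its set of limit points is connected. A countable connected metric space is a single point.
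\end{proof}

\section{Proof of main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{main}}
Existence is Proposition \ref{existence}. Let $g$ be the profile from Proposition \ref{convergence}. Every limit of the dilations of $\psi$ equals $g(r/t)$, so their precompactness on $\{0<r\leq t\}$ gives (1). Part (3) is Lemma \ref{unique}.

For (2), we subtract a multiple of $\pi$ and assume $g=g_a$. This does not affect admissibility. Let $\eps>0$ be small and fixed. By \eqref{dissipation}, for every large $q_0$ we can choose $p_0\in[(1-2\eps)q_0,(1-\eps)q_0]$ so that the times $s=\log p_0$ satisfy the hypothesis of Lemma \ref{PS} as $q_0\to\infty$. Translate and rescale the diamond $\{p_0\leq p\leq q\leq q_0\}$ to $\D_1$.

Since $g$ is smooth and vanishes at $y=0$, the solution $g(r/t)$ has $\delta(1)\leq C_g\eps$ on this diamond. By \eqref{strong} and the convergence in $C^\infty_{\mathrm{loc}}$, the solution $\psi$ has $\delta(1)\lesssim C_g\eps+o(1)$. So, for small $\eps$, Theorem \ref{epsreg} applies for all large $q_0$. Hence $\psi$ is smooth near every sufficiently late point of the axis. Transport along outgoing rays, as in the proof of Theorem \ref{epsreg}, gives smoothness in $\{t-r>T\}$.

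In the rescaled diamond, both $\psi$ and $g$ obey \eqref{holder}. Their difference tends to zero with all $L$-derivatives, uniformly on $\mathcal K\cap\{r\geq\kappa\}$ for each $\kappa>0$. Let $u,u_g$ and $F,F_g$ be the corresponding functions in Eq.~\eqref{u}. By \eqref{holder} they are $O(r^{-1/3})$ and $O(r^{-1})$ respectively, together with their $rL$-derivatives of order at most $k$. So $u-u_g$ and $F-F_g$ satisfy the hypotheses of Lemma \ref{linear} with a factor $o(1)$. Thus $u-u_g\to0$ uniformly on $\D_c$.

In the original variables this says that $|\psi(t,ty)-g(y)|=o(1)\,y$ uniformly for $y\leq c\eps/2$. Together with (1), this proves (2). \qed

\subsection{Proof of Theorem \ref{attractor}}
We first pass from $\Sigma$ to a light cone.

\begin{lemma}\label{reduction}
Let $n\geq3$. Assume \eqref{symbol} and that $\psi_0\to a$, $r\psi_1\to b$ as $r\to\infty$. There is a unique solution in $D^+(\Sigma)\cap\{p\leq1\}$. It is smooth, it is bounded for $r\geq1$, and its trace on $p=1$ satisfies \eqref{data}.

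If $\Sigma=\Sigma_0$, then $\psi\to\alpha=a$ uniformly in this region as $r\to\infty$. If $\Sigma=\{t=1\}$, then the dilations of $\psi(1+\cdot,\cdot)$ converge, locally uniformly on $\{0\leq t\leq r,\ r>0\}$, to a self-similar solution determined by $(a,b)$. In this case $\alpha$ is the value of that solution on $t=r$.
\end{lemma}

\begin{proof}
The region meets the axis only at $t=1$, where the local theory for Eq.~\eqref{u} applies. Away from the axis, Eq.~\eqref{w} is a wave equation in $1+1$ dimensions with globally Lipschitz nonlinearity. This gives existence, uniqueness and smoothness.

By \eqref{symbol}, the part of $\Sigma$ with $q\leq\lambda$ has energy $O(\lambda^{n-2})$. By energy conservation and \eqref{pointwise}, $\psi$ is bounded for $r\geq1$ in the region.

Write $\Sigma$ as a graph $p=p(q)$ and put $\beta=-p'(q)$. Then $\beta=1$ for the flat slice, and $\beta=(2q-1)^{-2}$ for $\Sigma_0$. With the tangent field $Y=\partial_q-\beta\partial_p$ we have
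\[
(1+\beta)w_q=Yw+\beta w_t,\qquad\partial_q^{j+1}w=Y\partial_q^jw+\beta\,\partial_q^{j-1}w_{pq}\quad(j\geq1).
\]
By \eqref{symbol}, Eq.~\eqref{w} and induction, $(rL)^j\psi$ and its $rY$-derivatives are bounded on $\Sigma\cap\{r\geq1\}$. Lemma \ref{crude} gives the derivative bounds in \eqref{data}.

For $\Sigma_0$, the incoming segments in the region have bounded length. Along them $w$ changes by $O(q^{m-1/2})$, so $\psi$ changes by $o(1)$. For the flat slice, the dilated data converge locally uniformly on $r>0$ to $(a,b/r)$. By continuous dependence, the dilated solutions converge in $\{t<r\}$ to the solution with these data, which is self-similar by uniqueness. The H\"older bounds extend the convergence up to $t=r$.
\end{proof}

Now let the data be as in Theorem \ref{attractor}. They have the same limits $(a,b)$ as the data of $\psi^*$. So Lemma \ref{reduction} gives $\alpha=g^*(1)$, and it gives $t|u-u^*|\to0$ uniformly in the region $p\leq1$ as $t\to\infty$. By Proposition \ref{existence}, the solution has a weak continuation to $\{p\geq1\}$, and every such continuation is admissible. Finally, for $n\geq4$,
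\[
\frac\pi2-g^*(1)=\arcsin\frac{n-3}{n-1}\geq\arcsin\frac13>\frac13 .
\]
By Lemma \ref{unique}, $g^*$ is the only profile with boundary value $\alpha$. Theorem \ref{main}, applied in the cone $\{t-1\geq r\}$, gives eventual smoothness and
\[
\sup_{0<r\leq t-1}\frac tr\,\Big|\psi(t,r)-g^*\Big(\frac r{t-1}\Big)\Big|\to0 .
\]
Since $g^*$ is smooth, we may replace $t-1$ by $t$ in its argument. This completes the proof. \qed

\end{document}
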